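\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ol}{\overline}
\newcommand{\abs}[1]{\left|#1\right|}
\renewcommand{\Re}{\operatorname{Re}}

\title[Escape loci and bifurcation loci are connected]{Connectedness of escape loci and bifurcation loci\\ for entire functions of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the parameter space of an arbitrary transcendental entire function with finitely many singular values. If there are at least two singular values, then the maps with an escaping singular value form a path connected set, and the bifurcation locus is path connected as well. Together with the theorem of Rempe and Schleicher on exponential maps, this shows that every such parameter space has a connected bifurcation locus.
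\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a transcendental entire function of \emph{finite type}, that is, with a finite number $m$ of singular values in $\C$. Its \emph{parameter space} $\M_f$ consists of all entire functions $\varphi\circ f\circ\psi^{-1}$ with $\varphi,\psi:\C\to\C$ quasiconformal. Eremenko and Lyubich \cite{EL} showed that $\M_f$ is a connected complex manifold of dimension $m+2$. We are interested in two of its subsets. The \emph{escape locus} $\E_f$ is the set of maps for which at least one singular value tends to $\infty$ under iteration. The \emph{bifurcation locus} $\B_f$ is the set of maps near which the Julia set does not move holomorphically.

For quadratic polynomials, Douady and Hubbard \cite{DH} described the escape locus by parameter rays and deduced that the Mandelbrot set is connected. The transcendental counterpart is the case $m=1$, the exponential family $e^z+\kappa$. There the escape locus has uncountably many path components, namely the parameter rays, some of them with an endpoint \cite{FRS,FS}. Using these rays and a detailed combinatorial study of hyperbolic components, Rempe and Schleicher \cite{RS} proved that the exponential bifurcation locus is connected.

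For $m\geq2$, Bogdanov \cite{B2,B3,B4} constructed maps of the form $p\circ\exp$, with $p$ a polynomial, whose singular values escape with prescribed addresses and potentials. In \cite{B4} he showed that they form multidimensional parameter rays, and in \cite{B5} he realized escaping singular orbits in more general families. These results produce escaping parameters, but do not say how they fit together. As far as we know, connectedness of $\B_f$ has been open for every $f$ with $m\geq2$, including $f=\cos$.

We settle these connectedness questions for all functions of finite type. The first result shows that the exponential family is an exception: with a second singular value, the escape locus no longer falls into separate rays.

\begin{thm}[Connectedness of the escape locus]
\label{thm:escape}
Let $f$ be a transcendental entire function with $m$ singular values, $2\leq m<\infty$. Then any two points of $\E_f$ can be joined by a finite chain of holomorphic discs contained in $\E_f$. In particular, $\E_f$ is path connected.
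\end{thm}

The second result extends the theorem of Rempe and Schleicher to all parameter spaces.

\begin{thm}[Connectedness of the bifurcation locus]
\label{thm:bif}
Let $f$ be a transcendental entire function with $m<\infty$ singular values. Then $\B_f$ is the closure of $\E_f$ and is connected. If $m\geq2$, then $\B_f$ is path connected, and every component of $\M_f\setminus\B_f$, in particular every hyperbolic component, has connected boundary.
\end{thm}

\begin{remark}
For $m\geq2$ both theorems also hold in the two-parameter family $af+b$, $a\in\C^*$, $b\in\C$, for instance in the family $a\cos z+b$. There is no restriction on the order of growth, so dynamic rays need not exist. For $m=1$ we quote \cite{RS} and do not reprove it. We make no claim about connectedness of the smaller set on which all singular values escape.
\end{remark}

The proofs use neither combinatorics nor Thurston iteration. In the family $af+b$ we mark a fixed point $p$ with multiplier $\lambda$. The curves $\lambda=\mathrm{const}$, analogous to Milnor's curves $\mathrm{Per}_1(\lambda)$ \cite{M}, are planes with a discrete set removed, so Liouville's theorem holds on them. This forces every path component of the escape locus to reach $\abs\lambda=1$ (Proposition~\ref{prp:liouville} and Theorem~\ref{thm:slice}). Near a fiber on which $\lambda$ is a root of unity, parabolic implosion produces so many curves of escaping parameters that only one component can cross the fiber (Proposition~\ref{prp:parabolic}).

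Two of the ingredients are borrowed. Local maximum sets and the Liouville theorem for analytic multifunctions are classical, see \cite{Sl,A}, and we prove the versions we need. The use of implosion to copy a dynamical set into parameter space goes back to Shishikura \cite{Sh}.

\section{Prerequisites}

This section lists the known results on which we rely. All maps are transcendental entire functions of finite type, unless stated otherwise.

\subsection{Natural families and stability}
\label{subsec:stability}

Every such map $g$ has a repelling fixed point \cite{LZ}. Every cycle of petals at a parabolic point attracts a singular value \cite[Theorem~7]{Be}. By \cite[Lemma~1]{EL} there is $c>0$ such that
\begin{equation}
\label{eqn:expansion}
\abs{wg'(w)/g(w)}\geq c\log\abs{g(w)}\quad\text{whenever $\abs{g(w)}$ is large.}
\end{equation}

\begin{defn}[Natural family, activity]
A holomorphic family $(h_x)$ over a connected complex manifold is \emph{natural} if $h_x=\varphi_x\circ h_{x_0}\circ\psi_x^{-1}$ with quasiconformal maps $\varphi_x,\psi_x$ depending holomorphically on $x$. A singular value $s(x)$ is \emph{passive} at a parameter if the functions $x\mapsto h_x^n(s(x))$ form a normal family near that parameter, and \emph{active} otherwise.
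\end{defn}

The family $\M_f$ is locally natural, and affine maps act on it holomorphically by post-composition \cite[Section~3]{EL}. The next theorem is due to Eremenko and Lyubich \cite{EL}; we use the formulation of \cite[Theorem~E]{ABF}.

\begin{thm}[Stability]
\label{thm:stability}
In a natural family over a simply connected manifold, all singular values are passive everywhere if and only if there is a holomorphic motion of the Julia set, over the whole manifold, that conjugates the dynamics.
\end{thm}

So the bifurcation locus is the set where some singular value is active. We use two standard criteria. If a fixed point with non-constant holomorphic multiplier is indifferent at $x$, then some singular value is active at $x$. If a singular value is mapped to a repelling periodic point at $x$, and this relation does not persist near $x$, then that singular value is active at $x$.

\subsection{Motion of escaping points}
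\label{subsec:motion}

Put $J_R(g)=\{z:\abs{g^n(z)}\geq R\text{ for all }n\geq1\}$.

\begin{thm}[Motion near $\infty$ {\cite[Proposition~3.6]{R}}]
\label{thm:motion}
Let $(h_x)$ be a natural family over a ball, let $U$ be a relatively compact smaller ball, and let $x_0\in U$. Then there are $R>0$ and injective maps $\theta^x:J_R(h_{x_0})\to\C$, depending holomorphically on $x\in U$, such that $\theta^{x_0}=\mathrm{id}$ and $h_x\circ\theta^x=\theta^x\circ h_{x_0}$.
\end{thm}

We call $\theta$ the \emph{motion over $U$ based at $x_0$}. By the $\lambda$-lemma it is jointly continuous, also at $\infty$. Hence, if $\zeta\in J_R(h_{x_0})$ escapes, then $\theta^x(\zeta)$ escapes under $h_x$, locally uniformly in $x$.

By \cite[Theorem~1.1]{RSt}, the set $J_R(h_{x_0})$ contains a non-degenerate continuum of escaping points. We always denote such a continuum by $K$. Each point of $K$ lies in arbitrarily small non-degenerate subcontinua.

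Montel's theorem gives the following. If a singular value $s$ is active at a point of $U$, possibly in a subfamily, and $\zeta_1\neq\zeta_2$ lie in $K$, then arbitrarily close to that point the subfamily contains a solution of
\begin{equation}
\label{eqn:montel}
h_x^n(s(x))=\theta^x(\zeta_i)\quad\text{for some }n\geq0,\ i\in\{1,2\}.
\end{equation}

\begin{lmm}[Continuous potentials]
\label{lmm:potential}
Every non-degenerate subcontinuum $K'\subset K$ carries a probability measure $\mu$ with the following property. For each compact $U'\subset U$ there are $C,\beta>0$ such that
$$\mu\{\zeta:\abs{w-\theta^x(\zeta)}<r\}\leq Cr^\beta\qquad(x\in U',\ w\in\C,\ r>0).$$
In particular, $\int\log\abs{w-\theta^x(\zeta)}\,d\mu(\zeta)$ is continuous in $(x,w)$.
\end{lmm}
\begin{proof}
Project $K'$ orthogonally onto a non-degenerate segment, and lift normalized length by a Borel section. The resulting measure satisfies $\mu(Y)\leq C\operatorname{diam}Y$. On a ball $U''\Subset U$ containing $U'$ and $x_0$, the functions $\log\bigl(C/\abs{\theta^x(\zeta)-\theta^x(\zeta')}\bigr)$ are positive and pluriharmonic, for one large $C$. Harnack's inequality gives $\abs{\theta^x(\zeta)-\theta^x(\zeta')}\geq c\abs{\zeta-\zeta'}^{1/\beta}$ on $U'$, and the estimate follows. It makes the logarithms uniformly integrable, which gives continuity.
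\end{proof}

\subsection{Parabolic implosion}

Suppose that $h$ has a fixed point $p$ whose multiplier $\lambda_0$ is a primitive $q$-th root of unity. It is \emph{non-degenerate} if there is only one cycle of petals, that is, if $h^q(z)-z$ vanishes at $p$ to order exactly $q+1$.

The following theorem is due to Douady and Lavaurs \cite{D,L} and Shishikura \cite[Sections~4 and~7]{Sh}. See also \cite[Section~2.5]{K} for general $q$.

\begin{thm}[Convergence to Lavaurs maps]
\label{thm:implosion}
Let $p$ be non-degenerate and let $z$ lie in its parabolic basin. Then there is a non-constant entire function $L$ with the following property. Suppose that entire functions $h_k$ converge to $h$ locally uniformly, that $z_k\to z$, and that $h_k$ has a fixed point $p_k\to p$ with multiplier
$$\lambda_0\exp\frac{2\pi i}{q^2(n_k+\omega_k)},\qquad n_k\in\mathbb{N},\quad n_k\to\infty,\quad\omega_k\to\omega\in\C.$$
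Then $h_k^{qn_k}(z_k)\to L(\omega)$.
\end{thm}

Explicitly, $L(\omega)=\Psi(\mathrm{const}-\omega)$, where $\Psi$ is the entire extension of the inverse of a repelling Fatou coordinate.

\section{Escaping parameters with a marked fixed point}

Let $(f_t)_{t\in T}$ be a locally natural family over a connected complex manifold $T$. We work with the family
$$af_t+b,\qquad(t,a,b)\in\M:=T\times\C^*\times\C,$$
and denote its escape locus and bifurcation locus by $\E$ and $\B$. The sets $t=\mathrm{const}$ are called \emph{slices}. We first relate the two loci.

\begin{lmm}[Escape implies activity]
\label{lmm:escape_active}
If a singular value $v$ of $g$ escapes, then $e^\alpha v$ is active at $\alpha=0$ in the family $g_\alpha=e^\alpha g$. Moreover, $\B=\ol\E$.
\end{lmm}
\begin{proof}
Otherwise $w_n(\alpha):=g_\alpha^n(e^\alpha v)\to\infty$ uniformly on some disc $\abs\alpha\leq r$. If $\Re\alpha$ is very negative, then $g_\alpha$ maps the unit disc into itself and $e^\alpha v$ lies in that disc. Take the motion based at $0$ over a disc containing such an $\alpha$ and $\{\abs\alpha\leq r\}$, and for large $n$ put $z_n(\alpha)=\theta^\alpha(w_n(0))$. These points escape for all $\alpha$ in the disc, so $w_n\not\equiv z_n$.

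Since $z_{n+1}=g_\alpha(z_n)$ and $w_{n+1}=g_\alpha(w_n)$, there is $k\geq1$ such that for all large $n$
$$\log(w_n/z_n)=\delta_n\alpha^k+O(\alpha^{k+1}),\qquad\delta_n\neq0,\qquad\delta_{n+1}=\delta_n\,\frac{w_n(0)\,g'(w_n(0))}{g(w_n(0))}.$$
By \eqref{eqn:expansion} we have $\abs{\delta_{n+1}}\geq c\abs{\delta_n}\log\abs{w_{n+1}(0)}$, so $\delta_n\to\infty$. On the other hand, $\log w_{n+1}$ and $\log z_{n+1}$ have positive real part on $\abs\alpha\leq r$. Carath\'eodory's coefficient inequality gives $\abs{\delta_{n+1}}\leq4r^{-k}\log\abs{w_{n+1}(0)}$. Hence $\abs{\delta_n}\leq4/(cr^k)$, a contradiction.

Thus $\E\subset\B$. The set $\B$ is closed, and $\B\subset\ol\E$ by \eqref{eqn:montel}.
\end{proof}

From now on we assume that $m\geq2$. We fix a slice, write $f=f_t$, and denote the singular values of $f$ by $v_1,\dots,v_m$. Put
$$X=\{p\in\C:f'(p)\neq0\},\qquad\Omega=X\times\C^*,\qquad F_\lambda=X\times\{\lambda\}.$$
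For $x=(p,\lambda)\in\Omega$ define
\begin{equation}
\label{eqn:family}
h_x(z)=p+\lambda\,\frac{f(z)-f(p)}{f'(p)},\qquad s_j(x)=p+\lambda\,\frac{v_j-f(p)}{f'(p)}.
\end{equation}
Then $h_x$ is the unique map of the slice that fixes $p$ with multiplier $\lambda$, and the $s_j(x)$ are its singular values. This is a natural family over $\Omega$. Every map of the slice equals $h_x$ for some $x$ with $\abs\lambda>1$. We write $E\subset\Omega$ for the escape locus of this family, and we take closures in $\Omega$.

\begin{defn}[Escaping curves, classes]
An \emph{escaping curve} is an irreducible one-dimensional analytic subset of an open subset of $\Omega$ that is contained in $E$. It is \emph{horizontal} if $\lambda$ is constant on it. Two points of $E$ belong to the same \emph{class} if they are joined by a finite chain of escaping curves.
\end{defn}

\begin{lmm}[Curves in every ball]
\label{lmm:curves}
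Let $U\Subset\Omega$ be a ball. Every $x\in E\cap U$ lies on an escaping curve that is closed in $U$.
\end{lmm}
\begin{proof}
Let $s_j(x)$ escape, and take the motion over $U$ based at $x$. For large $n$, the point $\zeta=h_x^n(s_j(x))$ lies in $J_R(h_x)$. The holomorphic function $y\mapsto h_y^n(s_j(y))-\theta^y(\zeta)$ vanishes at $x$, and all its zeros lie in $E$. Its zero set contains the required curve.
\end{proof}

\begin{defn}[Maximum property]
A set $Q\subset\Omega$ has the \emph{maximum property} if the following holds. Let $\BB\Subset\Omega$ be a ball, let $x\in Q\cap\BB$, and let $\Phi$ be continuous on $\ol\BB$ and pluriharmonic in a neighborhood of $Q\cap\BB$. Then $\Phi(y)\geq\Phi(x)$ for some $y\in Q\cap\partial\BB$.
\end{defn}

Every class has the maximum property. Indeed, apply Lemma~\ref{lmm:curves} to a ball slightly larger than $\BB$, and use the maximum principle on the curve obtained.

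\begin{lmm}[Maximum principle]
\label{lmm:max}
Let $Q$ have the maximum property and let $W\Subset\Omega$ be open. Let $\Phi$ be continuous on $\ol W$ and pluriharmonic in a neighborhood of $Q\cap W$. Then for every $x\in\ol Q\cap W$ there is $y\in\ol Q\cap\partial W$ with $\Phi(y)\geq\Phi(x)$.
\end{lmm}
\begin{proof}
Otherwise, for small $\varepsilon>0$, the maximum of $\Phi(x)+\varepsilon\|x\|^2$ over $\ol Q\cap\ol W$ is attained at some $x_0\in W$. The function $\tilde\Phi=\Phi+\varepsilon\|x\|^2-\varepsilon\|x-x_0\|^2$ is pluriharmonic wherever $\Phi$ is. If $\BB\Subset W$ is a ball of radius $r$ about $x_0$, then $\tilde\Phi\leq\tilde\Phi(x_0)-\varepsilon r^2$ on $Q\cap\partial\BB$. This contradicts the maximum property at points of $Q$ close to $x_0$.
\end{proof}

The next lemma is the only step that needs two singular values. For exponential maps it fails, because each fiber is then a single conjugacy class.

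\begin{lmm}[No stable fibers]
\label{lmm:fibers}
For every $\lambda\in\C^*$, some singular value is active at some point in the subfamily $F_\lambda$.
\end{lmm}
\begin{proof}
We write $h_p$ and $s_j(p)$, since $\lambda$ is fixed.

Suppose first that $f$ has a critical point $c$, of local degree $d\geq2$. In the coordinate $u$ given by $z=p+(p-c)u$, the map $h_p$ becomes
$$u\mapsto\lambda\,\frac{f(p+(p-c)u)-f(p)}{(p-c)f'(p)}.$$
This extends holomorphically to $p=c$, where it is the polynomial $\lambda((1+u)^d-1)/d$. Two distinct repelling periodic points of this polynomial persist for $p$ near $c$. They give repelling periodic points $z_1(p),z_2(p)$ of $h_p$, holomorphic near $c$ and distinct for $p\neq c$.

Choose $j$ with $v_j\neq f(c)$. Then $s_j$ has a pole at $c$, so $f\circ s_j$ has an essential singularity there. The same is true for
$$\frac{h_p(s_j(p))-z_1(p)}{z_2(p)-z_1(p)}.$$
By Picard's theorem this non-constant function takes the value $0$ or $1$ near $c$. At such a point $s_j$ is active.

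Now suppose that $f$ has no critical points, so $X=\C$, and that all singular values are passive. By Theorem~\ref{thm:stability} the Julia set moves holomorphically over $\C$. For any three of its points $z_1,z_2,z_3$, the ratio $(z_3-z_1)/(z_2-z_1)$ is an entire function of $p$ omitting $0$ and $1$, hence constant. So the motion is given by affine maps $A_p$, and by the identity theorem $h_p\circ A_p=A_p\circ h_0$ on $\C$.

The points $A_p^{-1}(p)$ and $A_p^{-1}(s_j(p))$ depend continuously on $p$. They are fixed points and singular values of $h_0$, respectively, so they are constant. Therefore
$$\frac{s_1(p)-p}{s_2(p)-p}=\frac{v_1-f(p)}{v_2-f(p)}$$
is constant, which is false.
\end{proof}

Activity yields a family of escaping curves that cross the fiber. The family is thick enough to have a continuous potential.

\begin{lmm}[Walls]
\label{lmm:walls}
Let $\lambda_1\in\C^*$ and let $\Sigma\subset X$ be countable. There is $p_1\in X\setminus\Sigma$ with the following property. Let $D$ be a sufficiently small disc about $p_1$, and let $\Delta\ni\lambda_1$ be a Jordan domain, sufficiently small in terms of $D$. Then there are a relatively closed set $\Gamma\subset D\times\Delta$ and a continuous function $V$ on $\ol D\times\ol\Delta$ such that
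\begin{enumerate}
\item $\Gamma$ is a non-empty union of escaping curves, each of which projects onto $\Delta$;
\item $V$ is pluriharmonic off $\Gamma$, $V\leq0$ on $\partial D\times\ol\Delta$, and $V(p_1,\lambda_1)\geq1$.
\end{enumerate}
\end{lmm}
We call such a set $\Gamma$ a \emph{wall} at $\lambda_1$.
\begin{proof}
Let $s_j$ be active in $F_{\lambda_1}$ at $x_0$, and take the motion over a ball $U\ni x_0$. Put $H_\zeta(x)=h_x^n(s_j(x))-\theta^x(\zeta)$. By \eqref{eqn:montel} we can choose $n$ and $\zeta_0\in K$ so that $H_{\zeta_0}$ has a zero on the disc $U\cap F_{\lambda_1}$. No $H_\zeta$ with $\zeta\in K$ vanishes identically on this disc, since $s_j$ would then be passive. By Hurwitz's theorem, $H_\zeta$ has a zero on the disc for each of the uncountably many $\zeta\in K$ near $\zeta_0$. Different $\zeta$ give different zeros. After changing $\zeta_0$, we therefore have $H_{\zeta_0}(p_1,\lambda_1)=0$ with $p_1\notin\Sigma$.

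Let $D$ be so small that this is the only zero of $H_{\zeta_0}$ in $\ol D\times\{\lambda_1\}$. There are $\eta>0$ and a small non-degenerate subcontinuum $K'\ni\zeta_0$ such that, for small $\Delta$ and all $\zeta\in K'$,
$$\abs{H_\zeta}\geq\eta\ \text{ on }\partial D\times\ol\Delta,\qquad\abs{H_\zeta(p_1,\lambda_1)}\leq\eta/e.$$
Let $\Gamma$ be the union of the zero sets of these $H_\zeta$ in $D\times\Delta$. Each irreducible component of each zero set projects properly to $\Delta$, hence onto $\Delta$. With $\mu$ from Lemma~\ref{lmm:potential}, the function $V=-\int\log\abs{H_\zeta/\eta}\,d\mu(\zeta)$ satisfies (2).
\end{proof}

\begin{lmm}[Hitting a wall]
\label{lmm:hit}
Let $\Gamma\subset D\times\Delta$ be a wall at $\lambda_1$. Let $Q$ have the maximum property, and suppose that $(p_1,\lambda_1)\in\ol Q$. Let $\Phi_N$ be continuous functions on $\ol D\times\ol\Delta$, pluriharmonic near $Q\cap(D\times\Delta)$, with $\Phi_N(p_1,\lambda_1)=0$. Suppose that $\Phi_N\leq C$ on $\ol Q$ for a constant $C\geq0$, and that $\Phi_N\to-\infty$ uniformly on $\ol Q\cap(\ol D\times\partial\Delta)$ as $N\to\infty$. Then $Q$ meets $\Gamma$.
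\end{lmm}
\begin{proof}
Otherwise Lemma~\ref{lmm:max} applies to $\Phi_N+(C+1)V$. This function is at least $C+1$ at $(p_1,\lambda_1)$. For large $N$ it is at most $C$ on $\ol Q\cap\partial(D\times\Delta)$, a contradiction.
\end{proof}

We now come to the global part of the argument.

\begin{prp}[Liouville property]
\label{prp:liouville}
Let $Q\subset X\times\{\abs\lambda\geq1\}$ be non-empty and have the maximum property. Then there is $\lambda_1$ with $\abs{\lambda_1}=\inf_Q\abs\lambda$ such that $Q$ meets every wall at $\lambda_1$.
\end{prp}
\begin{proof}
For $p\in X$ put $S_p=\{0\}\cup\{1/\lambda:(p,\lambda)\in\ol Q\}$. These sets are the fibers of a closed subset of $X\times\{\abs\nu\leq1\}$. So for $\abs\xi=1$ the function
$$u_\xi(p)=\max_{\nu\in S_p}\Re(\xi\nu)\in[0,1]$$
is upper semicontinuous.

We claim that it is subharmonic. Let $\ol D\subset X$ be a closed disc, and let $H$ be continuous on $\ol D$ and harmonic in $D$, with $H\geq u_\xi$ on $\partial D$. Then $H\geq0$. Apply Lemma~\ref{lmm:max} to $\Re(\xi/\lambda)-H(p)$ on $D\times\{1/2<\abs\lambda<\ell\}$. Its boundary values on $\ol Q$ are at most $1/\ell$. Letting $\ell\to\infty$ gives $u_\xi\leq H$ in $D$, as claimed.

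Since $\C\setminus X$ is discrete, the bounded subharmonic function $u_\xi$ extends to $\C$ and is constant. This holds for all $\xi$, so the convex hull of $S_p$ does not depend on $p$. Let $1/\lambda_1\neq0$ be a point of largest modulus in this hull. It is an extreme point, so it lies in every $S_p$. Thus $F_{\lambda_1}\subset\ol Q$ and $\abs{\lambda_1}=\inf_Q\abs\lambda$. Now apply Lemma~\ref{lmm:hit} with $\Phi_N=N(\Re(\lambda_1/\lambda)-1)$.
\end{proof}

\section{Escape near parabolic fibers}

In this section $\lambda_0$ is a primitive $q$-th root of unity. Let $X_0$ be the set of $p\in X$ that are non-degenerate fixed points of $h_{(p,\lambda_0)}$. Near $\lambda_0$ we use the coordinate $\tau$ given by
$$\lambda(\tau)=\lambda_0\exp(2\pi i\tau/q^2),\qquad\abs\tau<1/2.$$

\begin{lmm}[Generic non-degeneracy]
\label{lmm:nondegenerate}
The set $X\setminus X_0$ is closed and discrete in $X$. In particular, $X_0$ is connected.
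\end{lmm}
\begin{proof}
It is the zero set of a holomorphic function of $p$, namely the coefficient of $(z-p)^{q+1}$ in $h_{(p,\lambda_0)}^q(z)-z$. So it suffices to find one point of $X_0$.

Since $f$ has a logarithmic tract over $\infty$, there is a univalent map $\phi$ on a right half-plane with $f\circ\phi=\exp$. By Koebe's theorem, $(\phi(r+u)-\phi(r))/\phi'(r)\to u$ locally uniformly as $r\to+\infty$. Put $p=\phi(r)$, so that $f'(p)\phi'(r)=e^r$. In the coordinate $u$ given by $z=p+\phi'(r)u$, the maps $h_{(p,\lambda_0)}$ then converge to $\lambda_0(e^u-1)$. This limit has one singular value, hence one cycle of petals. Thus $p\in X_0$ for large $r$.
\end{proof}

The wall lemma gave curves that cross the fiber. Implosion gives curves that run along it.

\begin{lmm}[Almost horizontal curves]
\label{lmm:horizontal}
Every $p_0\in X_0$ is the center of a disc $D_0\subset X_0$ with the following property. For all large $n$ there are relatively closed, non-empty sets $\Lambda_n\subset D_0\times\{\abs\tau<1/2\}$, and for all large $N$ there are continuous functions $\Phi_N$ on $D_0\times\{\abs\tau<1/2\}$, such that
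\begin{enumerate}
\item $\Lambda_n$ is a union of escaping curves that are holomorphic graphs over $D_0$, and $\abs\tau\leq2/n$ on $\Lambda_n$;
\item $\Phi_N$ is pluriharmonic off $\Lambda_N\cup\dots\cup\Lambda_{2N-1}$ and vanishes for $\tau=0$;
\item $\Phi_N\leq C-\log^+(N\abs\tau)$, with $C\geq0$ independent of $N$.
\end{enumerate}
\end{lmm}
\begin{proof}
Some singular value $s_j$ lies in the parabolic basin at $x_0=(p_0,\lambda_0)$. By non-degeneracy the petals vary continuously with $p$, so the same holds at $(p,\lambda_0)$ for $p$ near $p_0$. Put
$$x_n(p,\omega)=\Bigl(p,\lambda\Bigl(\frac1{n+\omega}\Bigr)\Bigr),\qquad G_n(p,\omega)=h_x^{qn}(s_j(x))\ \text{ at }x=x_n(p,\omega).$$
Theorem~\ref{thm:implosion} applies along every convergent sequence $(p_k,\omega_k)$. Hence $G_n$ converges locally uniformly, for $p$ near $p_0$ and $\omega\in\C$, to a holomorphic function $G$. The entire function $G(p_0,\cdot)$ is non-constant.

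Take the motion over a ball, based at $x_0$. Since $K$ is uncountable, there is $\omega_0$ with $\zeta_0:=G(p_0,\omega_0)\in K$ and $\partial_\omega G(p_0,\omega_0)\neq0$. Consider
$$H_{n,\zeta}(p,\omega)=G_n(p,\omega)-\theta^{x_n(p,\omega)}(\zeta).$$
By Rouch\'e's theorem there are $\varepsilon>0$, a disc $D_0$ about $p_0$ and a non-degenerate subcontinuum $K'\ni\zeta_0$ with the following property. For large $n$, $p\in D_0$ and $\zeta\in K'$, the function $H_{n,\zeta}(p,\cdot)$ has exactly one zero $\omega_{n,\zeta}(p)$ in $\abs{\omega-\omega_0}<\varepsilon$. This zero is holomorphic in $p$ and continuous in $(p,\zeta)$. Let $\Lambda_n$ be the union of the graphs $\tau=1/(n+\omega_{n,\zeta}(p))$, $\zeta\in K'$. Then (1) holds.

By Cauchy's estimates, the functions $H_{n,\zeta}$ are uniformly Lipschitz in $\omega$ on $\abs{\omega-\omega_0}\leq2\varepsilon$. So $\abs{\omega-\omega_{n,\zeta}(p)}<r\leq\varepsilon$ implies $\abs{H_{n,\zeta}(p,\omega)}<Cr$. With $\mu$ from Lemma~\ref{lmm:potential} we get
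$$\mu\{\zeta:\abs{\omega-\omega_{n,\zeta}(p)}<r\}\leq Cr^\beta,$$
uniformly in $n,p,\omega$. Consequently
$$u_n(p,\omega):=\int\log\abs{\omega-\omega_{n,\zeta}(p)}\,d\mu(\zeta)$$
is continuous and satisfies $u_n\geq\log^+\abs\omega-C$. Define
$$\Phi_N(p,\tau)=-\frac1N\sum_{n=N}^{2N-1}\int\log\abs{1-\tau(n+\omega_{n,\zeta}(p))}\,d\mu(\zeta).$$
This function is continuous and satisfies (2). With $\sigma=1/\tau$ we have
$$\Phi_N=\log\abs\sigma-\frac1N\sum_{n=N}^{2N-1}u_n(p,\sigma-n).$$
So (3) follows from the inequality
$$\frac1N\sum_{n=N}^{2N-1}\log^+\abs{\sigma-n}\geq\log\max(N,\abs\sigma)-C.$$
For $\abs\sigma\geq4N$ this holds because $\abs{\sigma-n}\geq\abs\sigma/2$. For $\abs\sigma<4N$ it follows from Stirling's formula, because the $k$-th smallest of the numbers $\abs{\sigma-n}$ is at least $(k-1)/2$.
\end{proof}

The following proposition is the central step of the proof.

\begin{prp}[One class at a parabolic fiber]
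\label{prp:parabolic}
There is a class $P(\lambda_0)$ that contains every non-horizontal escaping curve meeting $F_{\lambda_0}$.
\end{prp}
\begin{proof}
Write $F^0=X_0\times\{\lambda_0\}$.

\emph{Step 1. If the closure of a class $P$ meets $F^0$, then it contains $F^0$.}
Since $F^0$ is connected, it suffices to show that $\ol P\cap F^0$ is open in $F^0$. Let $(p_0,\lambda_0)\in\ol P\cap F^0$, apply Lemma~\ref{lmm:horizontal}, and let $D\Subset D_0$ be a disc about $p_0$. If $P$ meets $\Lambda_n$ for infinitely many $n$, then it contains graphs converging to the fiber, so $D\times\{\lambda_0\}\subset\ol P$.

Suppose instead that $P$ avoids $\Lambda_n$ for all large $n$, and that some point of $D\times\{\lambda_0\}$ is not in $\ol P$. Then there are a closed disc $D_1\subset D\setminus\{p_0\}$ and a small $\delta>0$ such that $\ol P$ avoids $D_1\times\{\abs\tau\leq\delta\}$. Let $H$ be harmonic on $D\setminus D_1$, equal to $0$ on $\partial D$, and equal on $\partial D_1$ to a constant so large that $H(p_0)>C$. We apply Lemma~\ref{lmm:max} to $\Phi_N+H$ on $(D\setminus D_1)\times\{\abs\tau<\delta\}$. Over $\partial D_1$ there are no points of $\ol P$. Over $\partial D$ the function is at most $C$. On $\abs\tau=\delta$ it is at most $C$ once $N$ is large. But its value at $(p_0,\lambda_0)$ is $H(p_0)>C$, a contradiction.

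\emph{Step 2. Exactly one class has a closure that meets $F^0$.}
Take a wall $\Gamma\subset D\times\Delta$ at $\lambda_0$ with $p_1\in X_0$ and $\Delta=\{\abs\tau<\delta\}$. Choose $D\Subset D_0$, where $D_0$ is the disc of Lemma~\ref{lmm:horizontal} about $p_1$.

Each curve of $\Gamma$ is non-horizontal and meets $D\times\{\lambda_0\}$. By Rouch\'e's theorem on a local parametrization, it meets every graph of $\Lambda_n$ once $n$ is large enough, depending on the curve. Let $P(\lambda_0)$ be the class of one curve of $\Gamma$. Then $P(\lambda_0)$ meets $F^0$ and contains $\Lambda_n$ for all large $n$. Hence it contains all of $\Gamma$.

Let $P$ be another class whose closure meets $F^0$. By Step~1, $(p_1,\lambda_0)\in\ol P$. Since $P$ avoids $\Lambda_n$ for large $n$, Lemma~\ref{lmm:hit} applies with the functions $\Phi_N$ of Lemma~\ref{lmm:horizontal}. So $P$ meets $\Gamma\subset P(\lambda_0)$, a contradiction.

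\emph{Step 3.} Let $Z$ be a non-horizontal escaping curve through $x'=(p',\lambda_0)$, and let $P$ be its class. By Step~2 it remains to show that $\ol P$ meets $F^0$. We may assume that $p'\notin X_0$. Take the motion over a ball $U$ based at $x'$, and a bidisc $D\times\Delta\Subset U$ about $x'$ with $\ol D\setminus\{p'\}\subset X_0$.

On a branch of $Z$ through $x'$, the marked fixed point has non-constant multiplier, and it is indifferent at $x'$. So some $s_k$ is active at $x'$ on this branch. Choose $\zeta_1\neq\zeta_2$ in $K$ outside the orbit of $s_k(x')$. By \eqref{eqn:montel} there are points $x_i\in Z$, $x_i\to x'$, each of which solves an equation $h_x^n(s_k(x))=\theta^x(\zeta)$ with $\zeta\in\{\zeta_1,\zeta_2\}$. None of these equations holds at $x'$. Let $Z_i$ be an irreducible component through $x_i$ of the corresponding solution set in $U$. Then $Z_i\subset P$ and $x'\notin Z_i$.

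If some $Z_i$ meets $\ol D\times\{\lambda_0\}$, then it meets $F^0$ and we are done. Otherwise we apply the maximum principle to $-\log\abs{\lambda-\lambda_0}$ on $Z_i$. It gives a point of $Z_i\cap\partial(D\times\Delta)$ at which $\abs{\lambda-\lambda_0}$ is no larger than at $x_i$. As $i\to\infty$, these points accumulate on $\partial D\times\{\lambda_0\}\subset F^0$.
\end{proof}

\section{Connectedness}

We first combine the two preceding sections within one slice.

\begin{thm}[One class in a slice]
\label{thm:slice}
All points of $E$ with $\abs\lambda\geq1$ belong to the same class.
\end{thm}
\begin{proof}
Let $\abs{\lambda_1}=1$. A curve of a wall at $\lambda_1$ projects onto a neighborhood of $\lambda_1$. So the classes $P(\lambda_0)$ coincide for all roots of unity $\lambda_0$ in that neighborhood. The circle is connected, hence $P(\lambda_0)=P_*$ is independent of $\lambda_0$. A non-horizontal escaping curve that meets $\abs\lambda=1$ has open projection, so it meets the fiber over some root of unity and lies in $P_*$.

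Suppose that $P\neq P_*$ is a class for which $Q=P\cap\{\abs\lambda\geq1\}$ is non-empty. Every escaping curve in $P$ is horizontal or avoids $\abs\lambda=1$. Therefore every escaping curve that meets $Q$ lies in $Q$, and $Q$ has the maximum property by Lemma~\ref{lmm:curves}. By Proposition~\ref{prp:liouville}, $Q$ meets a wall at some $\lambda_1$ with $\abs{\lambda_1}=\inf_Q\abs\lambda$. So $Q$ contains a curve that projects onto a neighborhood of $\lambda_1$. This contradicts the minimality of $\abs{\lambda_1}$.
\end{proof}

A point of the bifurcation locus need not lie on a holomorphic curve in that locus. We find paths through it as limits of Brownian paths on escaping curves. For the stochastic calculus used here, see \cite{RY}. Let $B$ be the set of $x\in\Omega$ such that $h_x$, regarded as a point of the slice in $\M$, belongs to $\B$.

\begin{lmm}[Paths in the bifurcation locus]
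\label{lmm:paths}
Every path component $P$ of $B$ that lies in $\{\abs\lambda>1\}$ has the maximum property.
\end{lmm}
\begin{proof}
Let $\BB$, $x\in P\cap\BB$ and $\Phi$ be as in the definition. By Lemma~\ref{lmm:escape_active}, $h_x$ is a limit of points of $\E$, lying in slices $t_i\to t$. The repelling fixed point persists, so in the coordinates \eqref{eqn:family} for $f_{t_i}$ these points are $x_i\to x$. For large $i$ these coordinates are defined on a fixed ball $U\Supset\BB$. Lemma~\ref{lmm:curves}, applied to $f_{t_i}$, gives escaping curves $Z_i\ni x_i$ that are closed in $U$. As $\B$ is closed and contains $\E$, all limit points of the sets $Z_i\cap\ol\BB$ lie in $B$.

Run Brownian motion on the normalization of $Z_i$, starting over $x_i$, and stop it when its image reaches $\partial\BB$. Parametrize the image $Y^i_r\in\C^2$ so that its total quadratic variation grows at unit rate until the stopping time $\rho_i$. Then $\mathbb{E}\rho_i\leq(\operatorname{diam}\BB)^2$. The Burkholder--Davis--Gundy inequality gives $\mathbb{E}\|Y^i_r-Y^i_{r'}\|^4\leq C\abs{r-r'}^2$. So the laws of the $Y^i$ are tight, and a subsequence converges to a continuous process $Y$ with $Y_0=x$ and values in $B\cap\ol\BB$. In particular, its paths lie in $P$. Since $\partial\BB$ is closed,
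$$\mathbb{P}(Y_r\in\partial\BB)\geq\limsup_i\mathbb{P}(Y^i_r\in\partial\BB)\geq1-(\operatorname{diam}\BB)^2/r.$$
Thus the first time $\rho$ at which $Y$ reaches $\partial\BB$ is almost surely finite.

Holomorphic polynomials in $Y^i$ are uniformly bounded martingales, so holomorphic polynomials in $Y$ are martingales. Hence $Y$ is a conformal martingale. Before time $\rho$ it stays in the open set where $\Phi$ is pluriharmonic, so by It\^o's formula $\Phi(Y)$ is a local martingale on $[0,\rho)$. It is bounded and continuous up to time $\rho$, and therefore $\mathbb{E}\,\Phi(Y_\rho)=\Phi(x)$. Some value $y$ of $Y_\rho$ thus satisfies $y\in P\cap\partial\BB$ and $\Phi(y)\geq\Phi(x)$.
\end{proof}

We can now treat the whole family $\M$. Taking $T$ to be a point gives the case of the family $af+b$.

\begin{thm}[Connectedness in $\M$]
\label{thm:general}
Let $m\geq2$. Any two points of $\E$ are joined by a finite chain of holomorphic discs in $\E$, and $\B$ is path connected.
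\end{thm}
\begin{proof}
An irreducible curve has connected normalization, so any two of its points are joined by a chain of discs in it. By Theorem~\ref{thm:slice}, the same is then true for the intersection of $\E$ with any slice. This intersection is non-empty by Lemma~\ref{lmm:walls}.

It remains to link nearby slices. Let a singular value $s$ escape at $(t_0,a,b)$, and consider the natural family $g_{t,\alpha}=e^\alpha(af_t+b)$ near $(t_0,0)$. As in Lemma~\ref{lmm:curves}, there is a holomorphic function
$$H(t,\alpha)=g_{t,\alpha}^n(s(t,\alpha))-\theta^{(t,\alpha)}(\zeta)$$
that vanishes at $(t_0,0)$ and all of whose zeros lie in $\E$. By Lemma~\ref{lmm:escape_active}, $H(t_0,\cdot)\not\equiv0$. By the Weierstrass preparation theorem, the zeros with small $\alpha$ form a finite branched cover of a small coordinate ball about $t_0$. Restrict it to the complex line through $t_0$ and a given point $t$ of this ball. An irreducible component through $(t_0,0)$ is then a curve in $\E$ that meets both the slice $t_0$ and the slice $t$. Since $T$ is connected, the first claim follows.

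As $\E\subset\B$, for the second claim it suffices to join any point of $\B$ to $\E$ within $\B$. In its slice, write the point as $h_x$ with $\abs\lambda>1$, and let $P$ be the path component of $x$ in $B$. The set $X\times\{\abs\lambda=1\}$ lies in $B$ by Subsection~\ref{subsec:stability}. It is path connected, and it meets $E$ by Lemma~\ref{lmm:walls}. So if $P$ meets this set, then $P$ meets $E$. Otherwise $P\subset\{\abs\lambda>1\}$. Then Lemma~\ref{lmm:paths} and Proposition~\ref{prp:liouville} show that $P$ meets a wall, and hence $E$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:escape} and~\ref{thm:bif}]
Let $T\to\M_f$, $t\mapsto f_t$, be the universal covering, and define $\pi:\M\to\M_f$ by $\pi(t,a,b)=af_t+b$. For fixed $(a,b)$ this is a covering map. So $\pi$ is a surjective submersion, $\E=\pi^{-1}(\E_f)$ and $\B=\pi^{-1}(\B_f)$. Lemma~\ref{lmm:escape_active} gives $\B_f=\ol{\E_f}$. For $m\geq2$, Theorem~\ref{thm:general} gives Theorem~\ref{thm:escape} and the path connectedness of $\B_f$.

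If $m=1$, then $\M_f$ consists of the maps $v+\gamma e^{Az}$ with $v\in\C$ and $\gamma,A\in\C^*$. Such a map is affinely conjugate to $e^z+\kappa$, where $e^\kappa=A\gamma e^{Av}$. In the coordinates $(v,A,e^\kappa)$, the set $\B_f$ is the product of $\C\times\C^*$ with the image under $\exp$ of the bifurcation locus of $e^z+\kappa$. The latter is connected by \cite{RS}.

Finally, let $m\geq2$ and let $W$ be a component of $\M_f\setminus\B_f$. Near any point with $a=0$, the maps $af_t+b$ send a fixed disc containing all their singular values into itself. So $\B$ is closed in the simply connected manifold $T\times\C^2$. Since $\B$ is connected, each component $\tilde W$ of its complement has connected complement. By unicoherence, $\partial\tilde W$ is connected. (For $T$ a point, this proves the statement on boundaries in the family $af+b$.)

The set $\tilde W\cap\M$ is connected, so we can choose $\tilde W$ with $\pi(\tilde W\cap\M)\subset W$. Then $\pi(\partial\tilde W)\subset\partial W$. Conversely, consider a path that starts in $\pi(\tilde W\cap\M)$ and runs in $W$ until it ends on $\partial W$. Lifting it with $(a,b)$ fixed, we see that its endpoint lies in $\pi(\partial\tilde W)$. Such endpoints are dense in $\partial W$. Thus $\partial W$ is the closure of a connected set, and so it is connected.
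\end{proof}

\end{document}
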